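\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Ri}{\mathcal{R}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\dx}{\,\mathrm{d}x}
\DeclareMathOperator{\dist}{dist}

\title{Free discontinuities and nonlinear potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 49J45, 74R10, 31C45}
\keywords{Free discontinuity problems, Griffith energy, strong minimizers, quasiconvexity, partial regularity}

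\begin{document}

\begin{abstract}
We prove that minimizers of vectorial free discontinuity problems with a nondegenerate convex bulk energy of $p$-growth have an essentially closed jump set, in every dimension and without structure conditions. In particular, the nonlinear Griffith model has strong minimizers in every dimension. For strongly quasiconvex bulk energies, minimizers are of class $C^{1}$ outside a closed set of dimension less than $n$. These results rest on a potential theoretic description of the regular points.
\end{abstract}

\maketitle

\section{Introduction}
We study minimizers of the free discontinuity functional
\begin{equation}\label{fun}
\Sp(\Omega)\ni w\mapsto\mathcal{F}(w):=\int_{\Omega}\left[F(\A w)+G(x,w)\right]\dx+\Hn(J_{w}),
\end{equation}
and we use their regularity to solve the associated strong problem, which is to minimize
\begin{equation}\label{strong}
\mathcal{E}(w,K):=\int_{\Omega\setminus K}\left[F(\A w)+G(x,w)\right]\dx+\Hn(K)
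\end{equation}
among relatively closed sets $K\subset\Omega$ and maps $w\in C^{1}(\Omega\setminus K,\R^{N})$. Here $\Omega\subset\R^{n}$ is open and bounded, $n\ge2$, the integrand $F\colon\X\to\R$ has $p$-growth for some $p\in(1,\infty)$, and $J_{w}$ is the jump set of $w$, also called the crack. Two settings are treated at once:
\begin{itemize}
\item[(a)] $\A w=\nabla w$, $\X=\R^{N\times n}$ and $\Sp(\Omega)=GSBV^{p}(\Omega,\R^{N})$, with $N\ge1$;
\item[(b)] $\A w=e(w)$ is the symmetric gradient, $N=n$, $\X=\R^{n\times n}_{\rm sym}$ and $\Sp(\Omega)=GSBD^{p}(\Omega)$.
\end{itemize}
The first contains vectorial Mumford--Shah functionals and the nonlinearly elastic fracture energies of \cite{dft}. The second contains Griffith's model \cite{fm} and its nonlinear versions \cite{cfi1}, where
\begin{equation}\label{grif}
F(\xi)=\left(\mu_{0}+\mathbb{C}\xi\cdot\xi\right)^{p/2},\qquad \mu_{0}>0,\quad\mathbb{C}\ \mbox{positive definite on }\X.
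\end{equation}

Three themes meet in this problem: the closedness of the crack, the singularities of elliptic systems, and nonlinear potentials. We briefly review them.

Minimizers of \eqref{fun} are produced by direct methods, but a priori their jump set could be dense. To pass from \eqref{fun} to \eqref{strong} one must prove that
\begin{equation}\label{closed}
\Hn\left((\Omega\cap\overline{J_{u}})\setminus J_{u}\right)=0.
\end{equation}
De Giorgi, Carriero \& Leaci \cite{dcl} did this for the Mumford--Shah functional. Their theorem was extended to the vectorial $p$-Dirichlet energy in \cite{cl}, to scalar convex integrands in \cite{ff,fmt}, and to planar vectorial problems in \cite{aff}. In setting (b), it was obtained by Conti, Focardi \& Iurlano \cite{cfi1} for $n=2$, and by Chambolle, Conti \& Iurlano \cite{cci} for quadratic energies in any dimension. The estimates of \cite{cfi2} yield it for \eqref{grif} when $n=3$.

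These proofs go through a lower density bound for $J_{u}$. That bound is derived from a Morrey estimate
\begin{equation}\label{morrey}
\int_{B_{s}}|\A h|^{p}\dx\lesssim s^{n-1+\beta}\int_{B_{1}}\left(1+|\A h|^{p}\right)\dx,\qquad\beta>0,\quad 0<s<1,
\end{equation}
for Sobolev minimizers $h$ of the bulk energy. For convex integrands without special structure, higher differentiability gives \eqref{morrey} only when $n\le3$, and this is where the existence theory for \eqref{grif} with $p\neq2$ stops in \cite{cfi2}. The obstruction is real. Estimate \eqref{morrey} implies H\"older continuity, whereas \v{S}ver\'ak \& Yan \cite{sy} found smooth uniformly convex integrands with unbounded minimizers in dimension five. For quasiconvex integrands even Lipschitz planar minimizers can be singular \cite{gt}, and the general theory for Sobolev minimizers is one of partial regularity \cite{af,ev}. Their singular set has dimension less than $n$, as shown by Kristensen \& Mingione \cite{km} for Lipschitz minimizers and recently by De Filippis, Kristensen, Mingione \& Strong \cite{dkms} without that restriction. To our knowledge, \eqref{closed} was open for general convex integrands when $n\ge4$, and for general quasiconvex ones a dense crack had not been excluded in any dimension.

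Our approach dispenses with both \eqref{morrey} and the density bound. Its iteration step and the form of its regularity criterion parallel the work of De Filippis \& Stroffolini \cite{ds}, which builds on \cite{df,kumi}. There, a rough datum enters one-scale estimates for an excess functional as a perturbation. The estimates are summed over the scales to keep the gradient averages bounded, and the finiteness of a nonlinear potential decides whether the iteration can go on. Here the potential is built from an excess that includes the crack. With $V(\xi):=(1+|\xi|^{2})^{(p-2)/4}\xi$, consider
\begin{equation}\label{pot}
\F(B):=\left(\fint_{B}|V(\A u)-(V(\A u))_{B}|^{2}\dx+\frac{\Hn(J_{u}\cap B)}{|B|}\right)^{1/2},\qquad
\mathbf{P}(x,r):=\int_{0}^{r}\F(B_{s}(x))\,\frac{\mathrm{d}s}{s}.
\end{equation}
Thus $\mathbf{P}$ combines the mean oscillations of $V(\A u)$ with a Wolff potential of the surface measure on $J_{u}$. Since the crack is itself an unknown, the finiteness of $\mathbf{P}$ cannot be assumed and has to be proved.

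\begin{definition}\label{d1}
A map $u\in\Sp(\Omega)$ is a local minimizer of \eqref{fun} if $\mathcal{F}(u)<\infty$ and $\mathcal{F}(u)\le\mathcal{F}(w)$ for all $w\in\Sp(\Omega)$ with $\{w\neq u\}\Subset\Omega$. Its regular set $\Omega_{u}$ consists of the points near which $u$ agrees almost everywhere with a $C^{1}$ map. Its singular set is $\Sigma_{u}:=\Omega\setminus\Omega_{u}$.
\end{definition}

The set $\Sigma_{u}$ is relatively closed and contains $J_{u}$. The assumptions quoted below are listed in Section \ref{assec}. Our main result is the following.

\begin{theorem}\label{t1}
Under assumptions \eqref{growth}, \eqref{conv} and \eqref{assg}, let $u$ be a local minimizer of \eqref{fun}. Then
$$
\Hn(\Sigma_{u}\setminus J_{u})=0,
$$
and in particular \eqref{closed} holds. Moreover, the set of points $x\in\Sigma_{u}$ at which
\begin{equation}\label{zero}
\lim_{r\to0}\frac{1}{r^{n-1}}\left(\int_{B_{r}(x)}|\A u|^{p}\,\mathrm{d}y+\Hn(J_{u}\cap B_{r}(x))\right)=0
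\end{equation}
has Hausdorff dimension at most $n-\min\{p,2\}$.
\end{theorem}

The singularities of the elastic field can therefore be added to the crack at no cost, and the strong problem has a solution in its classical form.

\begin{theorem}\label{t2}
Assume \eqref{growth} and \eqref{conv}, and let $G(x,y)=\kappa_{0}|y-g(x)|^{p}$ with $\kappa_{0}>0$ and $g\in L^{\infty}(\Omega,\R^{N})$. Then \eqref{strong} has a minimizer, and $\min\mathcal{E}=\min\mathcal{F}$. This applies to \eqref{grif} for all $n\ge2$ and $p>1$.
\end{theorem}

Without convexity we still confine the crack to a small closed set.

\begin{theorem}\label{t3}
Under assumptions \eqref{growth}, \eqref{sqc} and \eqref{assg}, there is $\gamma\equiv\gamma(n,N,p,L)>0$ such that $\dim_{\mathcal{H}}\Sigma_{u}\le n-\gamma$ for every local minimizer $u$ of \eqref{fun}.
\end{theorem}

Theorems \ref{t1} and \ref{t3} are derived from a pointwise criterion.

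\begin{theorem}\label{t4}
Under assumptions \eqref{growth}, \eqref{sqc} and \eqref{assg}, let $u$ be a local minimizer of \eqref{fun}. Then
$$
\Omega_{u}=\left\{x\in\Omega\colon\ \mathbf{P}(x,r)<\infty\ \mbox{for some }r\in(0,\dist(x,\partial\Omega))\right\},
$$
and $u\in C^{1,\alpha}_{\rm loc}(\Omega_{u},\R^{N})$ for some $\alpha\equiv\alpha(n,N,p,L)\in(0,1)$.
\end{theorem}

The proofs have two main points. First, on a ball of radius $r$ where the quantity in \eqref{zero} is small, we replace $u$ by a Sobolev almost minimizer, with an error that is small \emph{compared with the excess}. We use a truncation of the kind employed by Ambrosio \cite{am} for semicontinuity, but at a level $\lambda$ with $\lambda^{p}\gg1/r$. At this level it is cheap to cut the body along the exceptional set. Second, when the excess is large it need not decay on any given smaller ball; in the corresponding regime, \cite{ds} can rely on the regularity of $p$-harmonic maps. We show instead that the \emph{sum} of the excesses over the smaller balls decays. This forces $\mathbf{P}$ to be finite outside a small set, in the spirit of the dimension estimates via fractional differentiability of \cite{mi}.

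Let us also state the limits of our results. They are interior ones, and they require nondegeneracy, so $\mu_{0}=0$ in \eqref{grif} is not covered. We do not prove \eqref{closed} for quasiconvex integrands. In the absence of a crack, the type of bound in Theorem \ref{t3} is that of \cite{km,dkms}; the new content is its validity for \eqref{fun}.

\section{Preliminaries}
Here we fix the notation and the assumptions, and we collect the known results that will be used.

\subsection{Notation}
Constants denoted by $c$, and those implicit in ``$\approx$'', depend only on $\texttt{data}:=(n,N,p,L)$. Further dependencies are shown by subscripts. We write $(g)_{B}$ for the average of $g$ on $B$, and we omit the center of concentric balls. The kernel $\Ri$ of $\A$ consists of the constants in setting (a) and of the infinitesimal rigid motions in setting (b).

For the spaces $\Sp(\Omega)$ we refer to \cite{afp,dft,dm}. They are vector spaces whose elements satisfy $\A w\in L^{p}$ and $\Hn(J_{w})<\infty$. They contain $W^{1,p}$ and are stable under gluing along spheres. Moreover $\A w=\A w'$ almost everywhere on $\{w=w'\}$.

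Throughout, $u$ is a local minimizer of \eqref{fun}. For $B=B_{r}(x)\Subset\Omega$ we set
$$
\E(B):=|B|\,\F(B)^{2},\qquad \M(B):=\int_{B}(1+|\A u|^{p})\dx,\qquad\Theta(B):=\frac{\M(B)+\Hn(J_{u}\cap B)}{r^{n-1}}.
$$
Since $V$ is a diffeomorphism of $\X$, we can define $A_{B}\in\X$ by $V(A_{B})=(V(\A u))_{B}$. From $1+|V(\xi)|^{2}\approx(1+|\xi|)^{p}$ we obtain
\begin{equation}\label{theta}
\Theta(B)\approx r\left[(1+|A_{B}|)^{p}+\F(B)^{2}\right],\qquad (1+|A_{B}|)^{p}|B|\le c\,\M(B).
\end{equation}
For balls $B'\subset B$ we have
\begin{equation}\label{nest}
\E(B')\le\E(B),\qquad|V(A_{B'})-V(A_{B})|\le\left(|B|/|B'|\right)^{1/2}\F(B).
\end{equation}

\subsection{Tools for problems with $p$-growth}
Let $p_{-}:=\min\{p,2\}$ and $p_{+}:=\max\{p,2\}$. We call a convex function $\phi\colon[0,\infty)\to[0,\infty)$ with $\phi(1)>0$ \emph{balanced} if
\begin{equation}\label{bal}
\sigma^{p_{+}}\phi(t)\le\phi(\sigma t)\le\sigma^{p_{-}}\phi(t)\qquad\mbox{for }0<\sigma\le1,\ t\ge0.
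\end{equation}
In that case $\phi(s+t)\le c\phi(s)+c\phi(t)$. For $A\in\X$, the function
$$
\Phi_{A}(t):=(1+|A|+t)^{p-2}t^{2}
$$
is balanced, and $\Phi_{A}'(t)\approx\Phi_{A}(t)/t$. It is standard, see \cite{de}, that
\begin{equation}\label{vphi}
|V(\xi)-V(A)|^{2}\approx\Phi_{A}(|\xi-A|)\approx\Phi_{\xi}(|\xi-A|).
\end{equation}
For $\mu\in(0,1)$, $\zeta\in[0,1]$ and $t,y\ge0$ we also have
\begin{align}
\Phi_{\xi}(t)&\le c_{\mu}\Phi_{A}(t)+\mu|V(\xi)-V(A)|^{2},\label{shift}\\
\zeta^{p_{+}-1}\Phi_{A}'(t)\,y&\le\mu\zeta^{p_{+}}\Phi_{A}(t)+c_{\mu}\Phi_{A}(y).\label{young}
\end{align}
Indeed, let $\nu=\mu/c$. If $t\le\nu|\xi-A|$, then \eqref{shift} follows from \eqref{bal} and \eqref{vphi}; otherwise $1+|\xi|+t$ and $1+|A|+t$ are comparable, with constants depending on $\nu$. Inequality \eqref{young} is clear if $y\le\nu\zeta t$; otherwise $\zeta^{p_{+}-1}\Phi_{A}'(t)\le c\Phi_{A}'(\zeta t)\le c_{\nu}\Phi_{A}'(y)$.

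We will use the Poincar\'e and Korn inequalities in modular form \cite{de,drs}.

\begin{lemma}\label{korn}
Let $\phi$ be balanced, and let $w\in W^{1,1}(B_{R},\R^{N})$ satisfy $\phi(|Dw|)\in L^{1}(B_{R})$. Then
$$
\int_{B_{R}}\phi\left(\frac{|w-(w)_{B_{R}}|}{R}\right)\dx\le c\int_{B_{R}}\phi(|Dw|)\dx,\qquad
\inf_{\pi\in\Ri}\int_{B_{R}}\phi(|D(w-\pi)|)\dx\le c\int_{B_{R}}\phi(|\A w|)\dx.
$$
\end{lemma}

\subsection{Structural assumptions}\label{assec}
For some $L\ge1$ and all $\xi\in\X$, we assume that
\begin{equation}\label{growth}
F\in C^{2}(\X),\qquad L^{-1}|\xi|^{p}-L\le F(\xi)\le L(1+|\xi|)^{p},\qquad|D^{2}F(\xi)|\le L(1+|\xi|)^{p-2}.
\end{equation}
Ellipticity is imposed either as convexity,
\begin{equation}\label{conv}
D^{2}F(\xi)[\xi',\xi']\ge L^{-1}(1+|\xi|)^{p-2}|\xi'|^{2}\qquad\mbox{for all }\xi,\xi'\in\X,
\end{equation}
or as strong quasiconvexity,
\begin{equation}\label{sqc}
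\int_{B_{1}}\left[F(A+\A\varphi)-F(A)\right]\dx\ge L^{-1}\int_{B_{1}}\Phi_{A}(|\A\varphi|)\dx\qquad\mbox{for all }A\in\X,\ \varphi\in C^{\infty}_{c}(B_{1},\R^{N}).
\end{equation}
By scaling and density, \eqref{sqc} holds on any ball $B$ for $\varphi\in W^{1,p}_{0}(B,\R^{N})$. The lower order term is a Carath\'eodory function with
\begin{equation}\label{assg}
0\le G(x,y)\le L(1+|y|)^{p},\qquad|G(x,y)-G(x,y')|\le L(1+|y|+|y'|)^{p-1}|y-y'|.
\end{equation}

Set $F_{A}(\xi):=F(A+\xi)-F(A)-DF(A)\cdot\xi$. Integrating \eqref{growth} along segments, as in \cite{de}, gives
\begin{equation}\label{fa}
|F_{A}(\xi)|\le c\Phi_{A}(|\xi|),\qquad|DF_{A}(\xi)|\le c\Phi_{A}'(|\xi|).
\end{equation}
In the same way \eqref{conv} gives
\begin{equation}\label{mono}
\Phi_{A}(|\xi|)\le cF_{A}(\xi),\qquad\Phi_{A}(|\xi|)\le c\,DF_{A}(\xi)\cdot\xi.
\end{equation}
Hence \eqref{conv} implies \eqref{sqc} after enlarging $L$. From now on \eqref{growth}, \eqref{sqc} and \eqref{assg} are in force, and \eqref{conv} is mentioned when it is used.

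\subsection{On maps with a small jump set}
Fix $q:=(1+p)/2$. For a ball $B$ of radius $r$ and $z\in\Sp(B)$, put
$$
\mathfrak{S}(z;B):=r\left(\fint_{B}|\A z|^{q}\dx\right)^{1/q}.
$$
In setting (a), the next lemma is the Poincar\'e inequality of \cite{dcl} (see \cite[Theorem 4.14]{afp}), applied to truncations of the components. In setting (b), it is contained in the Poincar\'e--Korn inequality of Cagnetti, Chambolle \& Scardia \cite{ccs}.

\begin{lemma}\label{kp}
For every $z\in\Sp(B)$ there are a Borel set $\omega\subset B$ and $\pi\in\Ri$ such that
$$
|\omega|\le c\,\Hn(J_{z}\cap B)^{\frac{n}{n-1}},\qquad\int_{B\setminus\omega}|z-\pi|\dx\le c|B|\,\mathfrak{S}(z;B).
$$
\end{lemma}

Let $\tau:=8^{-n}/4$. By Lemma \ref{kp} and Chebyshev's inequality, there is $\eta\equiv\eta(\texttt{data})\in(0,1)$ with the following property. If $B$ is \emph{light} for $z$, meaning that $\Hn(J_{z}\cap B)\le\eta r^{n-1}$, then there is $\pi_{B}\in\Ri$ such that
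\begin{equation}\label{weak}
\left|\{x\in B\colon|z-\pi_{B}|>c\,\mathfrak{S}(z;B)\}\right|\le\tau|B|.
\end{equation}
An affine map that is bounded by $t$ on a fixed fraction of a ball is bounded by $ct$ on the whole ball. Therefore, if $B'\subset B$ are both light and the ratio of their radii is at least $1/8$, then
\begin{equation}\label{comp}
\|\pi_{B}-\pi_{B'}\|_{L^{\infty}(B)}\le c\,\mathfrak{S}(z;B).
\end{equation}

Minimizers need not be bounded. To handle $G$, we call a ball $B$ \emph{$M$-tame}, where $M\ge1$, if $|\{|u|\ge M\}\cap B|<|B|/2$. Every ball in $\Omega$ is $M$-tame for some $M$.

\begin{lemma}\label{tame}
Let $B_{r}(x)\Subset\Omega$ be $M$-tame, let $0<\rho\le r$, and assume that $\Theta(B_{s}(x))\le\eta$ for all $s\in[\rho,r]$. Then $|u|<c_{*}M$ in $B_{\rho}(x)$ outside a set of measure at most $\tau|B_{\rho}|$, where $c_{*}\equiv c_{*}(\textnormal{\texttt{data}})\ge1$. In particular $B_{\rho}(x)$ is $c_{*}M$-tame.
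\end{lemma}

\begin{proof}
The balls $B_{s}(x)$ with $s\in[\rho,r]$ are light for $u$. Moreover $r\le c$ and $\mathfrak{S}(u;B_{s})\le cs^{1-1/p}$. By \eqref{weak} and tameness, $\|\pi_{B_{r}}\|_{L^{\infty}(B_{r})}\le cM$. Summing \eqref{comp} over dyadic radii, we get
$$
\|\pi_{B_{\rho}}-\pi_{B_{r}}\|_{L^{\infty}(B_{\rho})}\le c\sum_{j\ge0,\ 2^{-j}r\ge\rho}\mathfrak{S}(u;B_{2^{-j}r})\le c.
$$
We conclude by applying \eqref{weak} on $B_{\rho}$.
\end{proof}

\section{Removal of the crack}
We begin with a truncation lemma of Whitney type.

\begin{lemma}\label{whit}
Let $z\in\Sp(B_{r})$ and $\lambda>0$. Let $E$ be the set of points $x\in B_{r/2}$ for which there is $s\in(0,r/2]$ with
\begin{equation}\label{bad}
\Hn(J_{z}\cap B_{s}(x))>\eta s^{n-1}\qquad\mbox{or}\qquad\fint_{B_{s}(x)}|\A z|^{q}\,\mathrm{d}y>\lambda^{q}.
\end{equation}
If $|E|<|B_{r/1000}|$, then there are $\tilde z\in W^{1,p}(B_{r/4},\R^{N})$ and $\pi\in\Ri$ such that
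$$
\tilde z=z\ \mbox{ a.e. in }B_{r/4}\setminus E,\qquad|\A\tilde z|\le c\lambda\ \mbox{ and }\ |\tilde z-\pi|\le c\lambda r\ \mbox{ a.e. in }B_{r/4}.
$$
\end{lemma}

\begin{proof}
The set $E$ is open. Put $D:=B_{r/2}\setminus E$ and, for $0<\varepsilon<r/1000$, let $d(x):=\max\{\dist(x,D),\varepsilon\}$. The function $d$ is $1$-Lipschitz, and $d\le r/1000$ on $B_{r/4}$.

By Vitali's lemma there are finitely many points $x_{i}\in B_{r/4}$ such that, with $d_{i}:=d(x_{i})$, the balls $B_{d_{i}/50}(x_{i})$ are disjoint and the balls $B_{d_{i}/10}(x_{i})$ cover $B_{r/4}$. Let $U_{i}:=B_{d_{i}/5}(x_{i})$. If $U_{i}$ meets $U_{k}$, then $2/3\le d_{k}/d_{i}\le3/2$. So the $U_{i}$ have bounded overlap, and there is a smooth partition of unity $\{\psi_{i}\}$ on $B_{r/4}$, subordinate to them, with $|D\psi_{i}|\le c/d_{i}$.

Choose $y_{i}\in D$ with $|y_{i}-x_{i}|<2d_{i}$. The ball $U_{i}^{*}:=B_{3d_{i}}(y_{i})$ contains $U_{i}$ and is light for $z$. Set
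$$
\pi_{i}:=\pi_{U_{i}^{*}},\qquad z_{\varepsilon}:=\sum_{i}\psi_{i}\pi_{i}.
$$
If $U_{i}$ meets $U_{k}$, then $U_{i}^{*}$ and $U_{k}^{*}$ lie in the light ball $B_{10d_{i}}(y_{i})$. Since $y_{i}\in D$, \eqref{comp} yields $|\pi_{i}-\pi_{k}|\le c\lambda d_{i}$ on $U_{i}$. As $\A\pi_{k}=0$ and $\sum_{k}D\psi_{k}=0$, it follows that $|\A z_{\varepsilon}|\le c\lambda$ in $B_{r/4}$.

Let $x\in D\cap B_{r/4}$ be a point of approximate continuity of $z$. If $x\in U_{i}$, then $d_{i}\le2\varepsilon$ and $U_{i}^{*}\subset B_{6d_{i}}(x)$. Given $\nu>0$, for small $\varepsilon$ we have $|z-z(x)|\le\nu$ on three quarters of $U_{i}^{*}$. By \eqref{weak}, we also have $|z-\pi_{i}|\le c\lambda\varepsilon$ on three quarters of $U_{i}^{*}$. Thus $|\pi_{i}(x)-z(x)|\le c(\nu+\lambda\varepsilon)$, and $z_{\varepsilon}\to z$ almost everywhere in $D\cap B_{r/4}$.

By the inequalities of Korn and Morrey, there are $\pi_{\varepsilon}\in\Ri$ such that $z_{\varepsilon}-\pi_{\varepsilon}$ is bounded in $W^{1,p}(B_{r/4})$ and $|z_{\varepsilon}-\pi_{\varepsilon}|\le c\lambda r$. Along a sequence $\varepsilon\to0$ the maps $\pi_{\varepsilon}$ stay bounded, because $z_{\varepsilon}$ converges on a set of positive measure. Any weak limit $\tilde z$ of a subsequence has the required properties.
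\end{proof}

Given $\ee\ge0$, we call $v\in W^{1,p}(B_{R},\R^{N})$ an \emph{$\ee$-minimizer} in $B_{R}$ if
$$
\int_{B_{R}}F(\A v)\dx\le\int_{B_{R}}F(\A v+\A\varphi)\dx+\ee\qquad\mbox{for all }\varphi\in W^{1,p}_{0}(B_{R},\R^{N}).
$$
The property passes to smaller balls. The following proposition is the only place where the minimality of $u$ is used directly.

\begin{proposition}\label{remove}
For $\delta\in(0,1)$ and $M\ge1$ there are $\Theta_{0}\in(0,\eta]$ and $c_{0}\ge1$, depending on $(\textnormal{\texttt{data}},\delta,M)$, with the following property. If $B=B_{r}(x_{0})\Subset\Omega$ is $M$-tame and $\Theta(B)\le\Theta_{0}$, then there is an $\ee$-minimizer $v$ in $B_{r/8}(x_{0})$ with
\begin{equation}\label{def}
\ee=\delta\,\E(B)+c_{0}r^{2}\M(B)
\end{equation}
and
\begin{equation}\label{close}
\int_{B_{r/8}}|V(\A u)-V(\A v)|^{2}\dx+\Hn(J_{u}\cap B_{r/8})\le\delta\,\E(B).
\end{equation}
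In particular, $\int_{B_{r/8}}|V(\A v)-V(A_{B})|^{2}\dx\le4\E(B)$.
\end{proposition}

\begin{proof}
Write $A:=A_{B}$, $a:=1+|A|$, $\E:=\E(B)$ and $\Theta:=\Theta(B)$. Set $z:=u-A(x-x_{0})$ and $g:=|\A z|$. Let $m$ be a large integer, to be chosen in terms of $(\texttt{data},\delta)$. The threshold $\Theta_{0}$ will be small in terms of $m$ and $M$. Recall from \eqref{theta} that $ra^{p}\le c\Theta$ and $\E\le c\Theta r^{n-1}$.

\subsection*{Step 1: choice of the level}
For $k=1,\dots,m$, let $\lambda_{k}:=2^{k}(m/r)^{1/p}$. If $\Theta_{0}$ is small, then
\begin{equation}\label{levels}
\lambda_{1}/2\ge a+M,\qquad\lambda_{m}r\le1,\qquad2^{mp}m^{2}\,\Theta^{1/(n-1)}\le1.
\end{equation}
Let $E'$ be the set of points of $B_{r/2}$ satisfying the first alternative in \eqref{bad}. Let $E''_{k}$ be the set of those satisfying the second one with $\lambda=\lambda_{k}$.

Vitali's lemma gives disjoint balls in $B$, with radii $s_{i}$, such that $|E'|\le c\sum_{i}s_{i}^{n}$ and $\sum_{i}s_{i}^{n-1}\le c\,\Hn(J_{u}\cap B)$. Hence
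$$
|E'|\le c\,\Hn(J_{u}\cap B)^{\frac{n}{n-1}}\le cr\,\Theta^{1/(n-1)}\E,\qquad\mbox{and so}\qquad\lambda_{m}^{p}|E'|\le\frac{c\E}{m}.
$$
The weak type estimate for the maximal function gives $|E''_{k}|\le c\lambda_{k}^{-q}\int_{B\cap\{g>\lambda_{k}/2\}}g^{q}\dx$. Since $q<p$, and $g^{p}\le c\Phi_{A}(g)$ where $g\ge a$, we find
$$
\sum_{k=1}^{m}\lambda_{k}^{p}|E''_{k}|\le c\int_{B}g^{q}\sum_{k\colon\lambda_{k}<2g}\lambda_{k}^{p-q}\dx\le c\int_{B\cap\{g\ge a\}}g^{p}\dx\le c\E.
$$
Thus, for some $k$, the level $\lambda:=\lambda_{k}$ and the set $E:=E'\cup E''_{k}$ satisfy
\begin{equation}\label{small}
\frac{|E|}{r}\le\lambda^{p}|E|\le\frac{c\E}{m}.
\end{equation}

In particular $|E|\le c\Theta r^{n}$, so Lemma \ref{whit} applies for small $\Theta_{0}$. Define $v:=\tilde z+A(x-x_{0})$ on $B_{r/4}$. Then
\begin{equation}\label{vprop}
v=u\ \mbox{ a.e. in }B_{r/4}\setminus E,\qquad|\A v|\le c\lambda,\qquad|v|\le cM.
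\end{equation}
To see the last bound, note that $|v-\pi|\le c\lambda r\le c$. Moreover $|v|=|u|<c_{*}M$ on at least half of $B_{r/4}$, by Lemma \ref{tame} with $\rho=r$. Hence $|\pi|\le cM$ in $B_{r/4}$.

\subsection*{Step 2: comparison}
By Fubini's theorem there is $\rho\in(r/8,r/4)$ with two properties. First, $\Hn(E\cap\partial B_{\rho})\le8|E|/r$. Second, $u$ and $v$ have the same approximate limit at $\Hn$-almost every point of $\partial B_{\rho}\setminus E$.

Given $\varphi\in W^{1,p}_{0}(B_{\rho},\R^{N})$, let $w:=v+\varphi$ in $B_{\rho}$ and $w:=u$ elsewhere. Up to an $\Hn$-null set, $J_{w}\cap\overline{B_{\rho}}\subset E\cap\partial B_{\rho}$. The minimality of $u$ gives
$$
\int_{B_{\rho}}\left[F(\A u)+G(x,u)\right]\dx+\Hn(J_{u}\cap B_{\rho})\le\int_{B_{\rho}}\left[F(\A v+\A\varphi)+G(x,v+\varphi)\right]\dx+\frac{8|E|}{r}.
$$
Outside $E$ we may replace $u$ by $v$ on the left. On $E$, by \eqref{growth}, \eqref{assg}, \eqref{levels} and \eqref{vprop},
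$$
F(\A u)+G(x,u)\ge F(\A v)+G(x,v)+L^{-1}|\A u|^{p}-c\lambda^{p}.
$$
Together with \eqref{small} and \eqref{assg}, this yields
\begin{multline}\label{key}
\frac1L\int_{E\cap B_{\rho}}|\A u|^{p}\dx+\Hn(J_{u}\cap B_{\rho})\\
\le\int_{B_{\rho}}\left[F(\A v+\A\varphi)-F(\A v)\right]\dx+c_{M}\int_{B_{\rho}}\left(|\varphi|+|\varphi|^{p}\right)\dx+\frac{c\E}{m}.
\end{multline}
Take $\varphi=0$. The quantity $|V(\A u)-V(\A v)|^{2}$ vanishes outside $E$ and is at most $c(|\A u|^{p}+\lambda^{p})$ on $E$. So, for $m$ large, \eqref{close} holds, even with $B_{\rho}$ in place of $B_{r/8}$. In particular,
\begin{equation}\label{vexc}
\int_{B_{\rho}}\Phi_{A}(|\A v-A|)\dx\le c\E.
\end{equation}

\subsection*{Step 3: almost minimality}
Put $\xi:=\A v-A$. By \eqref{fa} and \eqref{young},
$$
F_{A}(\A\varphi+\xi)-F_{A}(\xi)\ge F_{A}(\A\varphi)-\frac{1}{2L}\Phi_{A}(|\A\varphi|)-c\Phi_{A}(|\xi|).
$$
We integrate, and use $\int_{B_{\rho}}\A\varphi\dx=0$, \eqref{sqc} and \eqref{vexc}:
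$$
\int_{B_{\rho}}\left[F(\A v+\A\varphi)-F(\A v)\right]\dx\ge\frac{1}{2L}\int_{B_{\rho}}\Phi_{A}(|\A\varphi|)\dx-c\E.
$$
It therefore suffices to test the $\ee$-minimality with maps $\varphi$ such that $\int_{B_{\rho}}\Phi_{A}(|\A\varphi|)\dx\le c\E$.

Integration along coordinate lines gives $\|\varphi\|_{L^{s}}\le cr\|\A\varphi\|_{L^{s}}$ for $s=1$ and $s=p$. In setting (b) this uses only the entries $\partial_{i}\varphi^{i}$. Next, for small $\Theta_{0}$ and any constant $c_{M}$ as above, we have
$$
c_{M}\left(rt+r^{p}t^{p}\right)\le\frac1m\Phi_{A}(t)+c_{m,M}\,r^{2}a^{p}\qquad\mbox{for all }t\ge0.
$$
For $t\ge a$ this holds because $\Phi_{A}(t)\ge t^{p}/2$ and $r$ is small. For $t\le a$ we have $r^{p}t^{p}\le rt$ and $\Phi_{A}(t)\ge a^{p-2}t^{2}/2$, so it follows from Young's inequality and $a^{2-p}\le a^{p}$. By \eqref{theta}, the term containing $c_{M}$ in \eqref{key} is then at most $c\E/m+c_{m,M}r^{2}\M(B)$. Choosing $m$ large gives \eqref{def}.
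\end{proof}

\section{Caccioppoli inequality}
The next inequality is that of Evans \cite{ev}. We include the argument in order to follow the dependence on $\ee$.

\begin{lemma}\label{cacc}
Let $v$ be an $\ee$-minimizer in $B_{2s}$, let $\ell$ be affine, and set $A:=\A\ell$. Then
$$
\int_{B_{s}}|V(\A v)-V(A)|^{2}\dx\le c\int_{B_{2s}}\Phi_{A}\left(\frac{|v-\ell|}{s}\right)\dx+c\,\ee.
$$
\end{lemma}

\begin{proof}
Let $z:=v-\ell$ and $s\le s_{1}<s_{2}\le2s$. Take $\zeta\in C^{1}_{c}(B_{s_{2}})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{s_{1}}$ and $|D\zeta|\le2/(s_{2}-s_{1})$. Set
$$
I:=\int_{B_{s_{2}}\setminus B_{s_{1}}}\left[\Phi_{A}(|\A z|)+\Phi_{A}\left(\frac{|z|}{s_{2}-s_{1}}\right)\right]\dx.
$$
We use \eqref{sqc}, \eqref{fa}, and the $\ee$-minimality with $\varphi=-\zeta z$:
\begin{align*}
\frac1L\int_{B_{s_{1}}}\Phi_{A}(|\A z|)\dx&\le\int_{B_{s_{2}}}F_{A}(\A(\zeta z))\dx\le\int_{B_{s_{2}}}F_{A}(\A z)\dx+cI\\
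&\le\int_{B_{s_{2}}}F_{A}(\A((1-\zeta)z))\dx+\ee+cI\le cI+\ee.
\end{align*}
Filling the hole and using \eqref{bal}, we see that $f(t):=\int_{B_{t}}\Phi_{A}(|\A z|)\dx$ satisfies
$$
f(s_{1})\le\frac{c}{c+1}f(s_{2})+\left(\frac{s}{s_{2}-s_{1}}\right)^{p_{+}}\int_{B_{2s}}\Phi_{A}\left(\frac{|z|}{s}\right)\dx+\ee.
$$
The iteration lemma \cite[Lemma 6.1]{giu} and \eqref{vphi} complete the proof.
\end{proof}

Caccioppoli inequalities give compactness of blow-up sequences, as in \cite{eg}. We need a version with no restriction on the size of the averages or of the excess. In what follows, $(v,A,Y,\ee)$ is a \emph{configuration} in $B_{R}$ if $v$ is an $\ee$-minimizer in $B_{R}$, $A\in\X$, and
$$
\int_{B_{R}}|V(\A v)-V(A)|^{2}\dx\le Y.
$$
The rescaling $v\mapsto v(Rx)/R$ reduces to the case $R=1$; it divides $Y$ and $\ee$ by $R^{n}$.

\begin{lemma}\label{blow}
Let $(v_{j},A_{j},Y_{j},\ee_{j})$ be configurations in $B_{1}$ with $Y_{j}>0$ and $\ee_{j}/Y_{j}\to0$. Define $t_{j}>0$ by $\Phi_{A_{j}}(t_{j})=Y_{j}$, and set $\phi_{j}(t):=\Phi_{A_{j}}(t_{j}t)/Y_{j}$. After passing to a subsequence, the following hold.
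\begin{itemize}
\item[(i)] The functions $\phi_{j}$ converge locally uniformly to a balanced function $\phi$.
\item[(ii)] There are affine maps $\ell_{j}$ with $\A\ell_{j}=A_{j}$ such that $w_{j}:=(v_{j}-\ell_{j})/t_{j}$ converges weakly in $W^{1,p_{-}}(B_{1})$ to a map $w$. The integrals $\int_{B_{1}}\phi_{j}(|Dw_{j}|)\dx$, $\int_{B_{1}}\phi(|Dw|)\dx$ and $\int_{B_{1}}|w|\dx$ are bounded by $c$.
\item[(iii)] For all balls $B_{2s}(y)\Subset B_{1}$, affine maps $\ell$ and $\mu\in(0,1)$,
$$
\limsup_{j\to\infty}\frac{1}{Y_{j}}\int_{B_{s}(y)}|V(\A v_{j})-V(A_{j}+t_{j}\A\ell)|^{2}\dx\le c_{\mu}\int_{B_{2s}(y)}\phi\left(\frac{|w-\ell|}{s}\right)\dx+c\mu s^{n}\phi(|\A\ell|).
$$
\end{itemize}
\end{lemma}

\begin{proof}
We have $\phi_{j}(t)=\big(\frac{b_{j}+t}{b_{j}+1}\big)^{p-2}t^{2}$ with $b_{j}=(1+|A_{j}|)/t_{j}$. We may assume that $b_{j}$ converges in $[0,\infty]$, which gives (i).

By \eqref{vphi} and Lemma \ref{korn}, we can choose $\ell_{j}$ so that $\int_{B_{1}}[\phi_{j}(|w_{j}|)+\phi_{j}(|Dw_{j}|)]\dx\le c$. Since $\phi_{j}(1)=1$, \eqref{bal} shows that $w_{j}$ is bounded in $W^{1,p_{-}}$. Let $w$ be a weak limit. Denote mollification at scale $\nu$ by a superscript $\nu$. For fixed $\nu$, the maps $w_{j}^{\nu}$ converge to $w^{\nu}$ in $C^{1}(\overline{B_{1-2\nu}})$. Jensen's inequality and Fatou's lemma then give $\int_{B_{1}}\phi(|Dw|)\dx\le c$, and (ii) follows.

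For small $\nu$, Jensen's inequality also gives
$$
\int_{B_{2s}(y)}\phi_{j}\left(\frac{|w_{j}-w_{j}^{\nu}|}{s}\right)\dx\le\int_{B_{1}}\phi_{j}\left(\frac{\nu}{s}|Dw_{j}|\right)\dx\le\frac{c\nu}{s},
$$
and the same bound holds for $\phi$ and $w$. Letting $j\to\infty$ and then $\nu\to0$, we obtain
$$
\limsup_{j\to\infty}\int_{B_{2s}(y)}\phi_{j}\left(\frac{|w_{j}-\ell|}{s}\right)\dx\le c\int_{B_{2s}(y)}\phi\left(\frac{|w-\ell|}{s}\right)\dx.
$$
Now apply Lemma \ref{cacc} to $v_{j}$ and the affine map $\ell_{j}+t_{j}\ell$. By \eqref{shift} and \eqref{vphi},
$$
\Phi_{A_{j}+t_{j}\A\ell}(t_{j}t)\le Y_{j}\left[c_{\mu}\phi_{j}(t)+c\mu\,\phi_{j}(|\A\ell|)\right],
$$
and (iii) follows.
\end{proof}

\section{The regime of small excess}
When the excess is small and the average is bounded, the problem can be linearized. The thresholds in this section may also depend on the modulus of continuity of $D^{2}F$ on bounded sets.

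\begin{lemma}\label{lin}
For every $\kappa>0$ there is $\theta\equiv\theta(\textnormal{\texttt{data}},\kappa)\in(0,1/4)$ with the following property. For every $T\ge1$ there is $\varepsilon\in(0,1)$ such that each configuration in $B_{R}$ with $|A|\le T$ and $Y\le\varepsilon R^{n}$ satisfies
$$
\int_{B_{\theta R}}|V(\A v)-(V(\A v))_{B_{\theta R}}|^{2}\dx\le\kappa\theta^{n}Y+\frac{\ee}{\varepsilon}.
$$
\end{lemma}

\begin{proof}
Let $R=1$; the number $\theta$ is fixed at the end. Suppose that, for some $T$, the claim fails for every $\varepsilon=1/j$. The left-hand side is at most $Y$, so we obtain configurations with $0<Y_{j}\le1/j$ and $\ee_{j}\le Y_{j}/j$. We may assume that $A_{j}\to A_{\infty}$. In Lemma \ref{blow} we then have $t_{j}\to0$ and $\phi(t)=t^{2}$.

Set $F_{j}(\xi):=F_{A_{j}}(t_{j}\xi)/Y_{j}$ and $\mathcal{A}:=(1+|A_{\infty}|)^{2-p}D^{2}F(A_{\infty})$. Then $DF_{j}(\xi)\to\mathcal{A}\xi$ locally uniformly, and $|DF_{j}(\xi)|\le c\phi_{j}'(|\xi|)$. For $\psi\in C^{\infty}_{c}(B_{1},\R^{N})$, almost minimality gives
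$$
-\frac{\ee_{j}}{Y_{j}}\le\int_{B_{1}}\int_{0}^{1}DF_{j}(\A w_{j}+\sigma\A\psi)\cdot\A\psi\,\mathrm{d}\sigma\dx.
$$
For large $\Lambda$, the integral of $\phi_{j}'(|\A w_{j}|)+|\A w_{j}|$ over $\{|\A w_{j}|>\Lambda\}$ is at most $c(\Lambda^{-1}+\Lambda^{1-p_{-}})$. So we can pass to the limit and obtain
$$
0\le\int_{B_{1}}\left[\mathcal{A}\A w\cdot\A\psi+\tfrac12\mathcal{A}\A\psi\cdot\A\psi\right]\dx.
$$
Replacing $\psi$ by its small multiples of both signs shows that $\int_{B_{1}}\mathcal{A}\A w\cdot\A\psi\dx=0$.

By \eqref{growth} and \eqref{sqc}, we have $|\mathcal{A}|\le L$ and $\int\mathcal{A}\A\psi\cdot\A\psi\dx\ge L^{-1}\int|D\psi|^{2}\dx$. Thus $w\in W^{1,2}(B_{1})$ solves a Legendre--Hadamard system with constant coefficients. Consequently $|Dw|+|D^{2}w|\le c$ in $B_{1/2}$, see \cite[Chapter 10]{giu}, with $c$ independent of $T$.

Apply Lemma \ref{blow}(iii) with $y=0$, $s=\theta$, and $\ell$ the first order Taylor polynomial of $w$ at the origin. This gives $\kappa\theta^{n}\le c_{\mu}\theta^{n+2}+c\mu\theta^{n}$. The inequality is false if we choose first $\mu$ and then $\theta$ small in terms of $(\texttt{data},\kappa)$.
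\end{proof}

We now transfer this decay to $u$.

\begin{proposition}\label{onestep}
There is $\theta_{0}\equiv\theta_{0}(\textnormal{\texttt{data}})\in(0,1/32)$ with the following property. For all $T,M\ge1$ there are $\varepsilon_{0}\in(0,1)$ and $c_{1}\ge1$ such that
$$
\F(B_{\theta_{0}r})\le\tfrac12\F(B_{r})+c_{1}r
$$
whenever $B_{r}\Subset\Omega$ is $M$-tame, $|V(A_{B_{r}})|\le T$, $\F(B_{r})\le\varepsilon_{0}$ and $r\le\varepsilon_{0}$.
\end{proposition}

\begin{proof}
Write $B:=B_{r}$. Take $\theta$ from Lemma \ref{lin} with $\kappa=8^{-n-2}$, and set $\theta_{0}:=\theta/8$. Take $\varepsilon$ from the same lemma, for the bound on $|A_{B}|$ implied by $|V(A_{B})|\le T$.

Let $\delta\in(0,1)$. By \eqref{theta}, if $\varepsilon_{0}$ is small in terms of $\delta$, $T$ and $M$, then Proposition \ref{remove} applies. It gives a configuration $(v,A_{B},4\E(B),\ee)$ in $B_{r/8}$, and $4\E(B)\le\varepsilon(r/8)^{n}$ for small $\varepsilon_{0}$. By \eqref{close} and Lemma \ref{lin},
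$$
\E(B_{\theta_{0}r})\le2\delta\E(B)+8\kappa\theta^{n}\E(B)+\frac{2}{\varepsilon}\left[\delta\E(B)+c_{0}r^{2}\M(B)\right].
$$
We divide by $|B_{\theta_{0}r}|=8^{-n}\theta^{n}|B|$ and choose $\delta$ so that $8^{n}\theta^{-n}(2+2/\varepsilon)\delta\le1/8$. Since $\M(B)\le c_{T}|B|$, we obtain $\F(B_{\theta_{0}r})^{2}\le\frac14\F(B)^{2}+c_{1}^{2}r^{2}$.
\end{proof}

\section{The regime of large excess}
In this section nothing is assumed on the size of the excess or of the averages. Write $\Delta_{h}g(x):=g(x+h)-g(x)$. For a configuration in $B_{R}$ and $\theta\in(0,1/8]$, set
$$
\mathfrak{O}(v;\theta):=\sup_{|h|\le\theta R}\int_{B_{R/2}}|\Delta_{h}V(\A v)|^{2}\dx.
$$
This quantity is nondecreasing in $\theta$ and is at most $4Y$. In the convex case we estimate it by difference quotients.

\begin{lemma}\label{lconv}
If \eqref{conv} holds, then every configuration satisfies $\mathfrak{O}(v;\theta)\le c\theta^{p_{-}}Y+c\,\ee$ for all $\theta\in(0,1/8]$.
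\end{lemma}

\begin{proof}
Let $R=1$, and let $v_{0}$ minimize $\int_{B_{1}}F(\A\,\cdot\,)\dx$ in $v+W^{1,p}_{0}(B_{1},\R^{N})$. Its Euler--Lagrange system and \eqref{mono} give
$$
\int_{B_{1}}|V(\A v)-V(\A v_{0})|^{2}\dx\le c\int_{B_{1}}\left[F(\A v)-F(\A v_{0})\right]\dx\le c\,\ee.
$$
It is therefore enough to prove that $\mathfrak{O}(v_{0};\theta)\le c\theta^{p_{-}}Y_{0}$, where $Y_{0}:=\int_{B_{1}}|V(\A v_{0})-V(A)|^{2}\dx$.

By Lemma \ref{korn}, there is an affine map $\ell$ with $\A\ell=A$ such that $z:=v_{0}-\ell$ satisfies $\int_{B_{1}}\Phi_{A}(|Dz|)\dx\le cY_{0}$. Let $0<|h|\le1/8$, and let $\zeta\in C^{1}_{c}(B_{3/4})$ be a cut-off function equal to one on $B_{1/2}$. We test the system $\operatorname{div}\Delta_{h}[DF(\A v_{0})]=0$ with $\zeta^{p_{+}}\Delta_{h}z$. Since $\A\Delta_{h}z=\Delta_{h}\A v_{0}$, \eqref{fa} and \eqref{mono} yield
$$
\int\zeta^{p_{+}}\Phi_{\A v_{0}(x)}(|\Delta_{h}\A v_{0}|)\dx\le c\int\zeta^{p_{+}-1}\Phi_{\A v_{0}(x)}'(|\Delta_{h}\A v_{0}|)\,|\Delta_{h}z|\dx.
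$$
We absorb a term by \eqref{young}. Then we use \eqref{bal}, \eqref{shift} and Jensen's inequality:
\begin{align*}
\int_{B_{1/2}}|\Delta_{h}V(\A v_{0})|^{2}\dx&\le c\int_{B_{3/4}}\Phi_{\A v_{0}(x)}(|\Delta_{h}z|)\dx\le c|h|^{p_{-}}\int_{B_{3/4}}\Phi_{\A v_{0}(x)}\left(\frac{|\Delta_{h}z|}{|h|}\right)\dx\\
&\le c|h|^{p_{-}}\left(\int_{B_{1}}\Phi_{A}(|Dz|)\dx+Y_{0}\right)\le c|h|^{p_{-}}Y_{0}.\qedhere
\end{align*}
\end{proof}

In the quasiconvex case compactness gives a weaker bound, which is enough for Theorem \ref{t3}.

\begin{lemma}\label{lqc}
For every $\kappa>0$ there is an integer $j\equiv j(\textnormal{\texttt{data}},\kappa)\ge8$ such that every configuration satisfies $\mathfrak{O}(v;1/j)\le\kappa Y+j\,\ee$.
\end{lemma}

\begin{proof}
Otherwise there are configurations in $B_{1}$ with $\mathfrak{O}(v_{j};1/j)>\kappa Y_{j}+j\ee_{j}$. The integrands may vary with $j$, since Lemma \ref{blow} uses only the constants in \eqref{growth} and \eqref{sqc}. We have $Y_{j}>0$ and $\ee_{j}\le4Y_{j}/j$, so that lemma applies.

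For $s<1/8$,cover $B_{1/2}$ by finitely many balls $B_{s/2}(y_{i})$, centered in $B_{1/2}$, such that the balls $U_{i}:=B_{2s}(y_{i})$ have bounded overlap. Let $\ell^{i}$ be the affine map with $D\ell^{i}=(Dw)_{U_{i}}$ and $(\ell^{i})_{U_{i}}=(w)_{U_{i}}$. If $1/j<s/2$, then
$$
\mathfrak{O}(v_{j};1/j)\le4\sum_{i}\int_{B_{s}(y_{i})}|V(\A v_{j})-V(A_{j}+t_{j}\A\ell^{i})|^{2}\dx.
$$
Lemma \ref{blow}(iii), Lemma \ref{korn} and Jensen's inequality give
$$
\kappa\le c_{\mu}\sum_{i}\int_{U_{i}}\phi\left(|Dw-(Dw)_{U_{i}}|\right)\dx+c\mu\int_{B_{1}}\phi(|Dw|)\dx.
$$
The sum tends to zero as $s\to0$. This is clear for continuous fields, and these are dense with respect to the modular because $\phi$ is balanced. Letting $s\to0$ and then $\mu\to0$, we reach a contradiction.
\end{proof}

These bounds give decay for the sum of the excesses of $u$. We call a set $t$-separated if its points have mutual distances at least $t$.

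\begin{proposition}\label{sum}
There are $\gamma\in(0,1)$ and $\theta\in(0,1/128]$, depending only on $\textnormal{\texttt{data}}$, with the following property. For every $M\ge1$ there are $\Theta_{1}>0$ and $c_{2}\ge1$ such that, if $B=B_{r}(x)\Subset\Omega$ is $M$-tame and $\Theta(B)\le\Theta_{1}$, then
\begin{equation}\label{sumdec}
\sum_{y\in P}\E(B_{\theta r}(y))\le\theta^{\gamma}\E(B)+c_{2}r^{2}\M(B)
\end{equation}
for every $(\theta r/64)$-separated set $P\subset B_{r/64}(x)$. If \eqref{conv} holds, the same is true for any prescribed $\gamma\in(0,p_{-})$, with $\theta,\Theta_{1},c_{2}$ depending also on $\gamma$.
\end{proposition}

\begin{proof}
Let $(v,A_{B},4\E(B),\ee)$ be the configuration in $B_{r/8}(x)$ given by Proposition \ref{remove}, with $\delta$ to be chosen. For $\theta\le1/128$, the balls $U_{y}:=B_{\theta r}(y)$, $y\in P$, lie in $B_{r/16}(x)$. Their overlap is bounded in terms of $n$. Moreover,
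$$
\int_{U_{y}}|V(\A v)-(V(\A v))_{U_{y}}|^{2}\dx\le c\fint_{\{|h|<2\theta r\}}\int_{U_{y}}|\Delta_{h}V(\A v)|^{2}\dx\,\mathrm{d}h.
$$
Summing over $y$ and using \eqref{close}, we find
$$
\sum_{y\in P}\E(U_{y})\le c\delta\,\E(B)+c\,\mathfrak{O}(v;16\theta).
$$

In general, apply Lemma \ref{lqc} with $\kappa$ small, set $\theta:=1/(16j)$, and then take $\delta$ small. By \eqref{def}, the right-hand side is at most $\frac12\E(B)+c_{2}r^{2}\M(B)$. We define $\gamma$ by $\theta^{\gamma}=1/2$.

Under \eqref{conv}, Lemma \ref{lconv} bounds the right-hand side by $c(\theta^{p_{-}}+\delta)\E(B)+cc_{0}r^{2}\M(B)$. Given $\gamma<p_{-}$, we choose $\theta$ and $\delta$ so that $c(\theta^{p_{-}}+\delta)\le\theta^{\gamma}$.
\end{proof}

\section{Excess decay and the regular set}
We iterate Proposition \ref{onestep}. As in \cite{ds}, the summability of the excess keeps the averages in the range where the one-scale estimate is available.

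\begin{proposition}\label{epsreg}
For $T,M\ge1$ there is $\varepsilon_{1}>0$ with the following property. Suppose that $B=B_{r}(x_{0})\Subset\Omega$ is $M$-tame, and that
$$
|V(A_{B})|<T,\qquad\F(B)<\varepsilon_{1},\qquad r<\varepsilon_{1}.
$$
Then there are a ball $U$ centered at $x_{0}$ and a constant $C$ such that
\begin{equation}\label{holder}
\F(B_{s}(y))\le Cs^{\alpha}\qquad\mbox{for all }y\in U,\ 0<s\le r/2,
\end{equation}
where $\alpha:=\log(3/4)/\log\theta_{0}$. Furthermore, $u\in C^{1,\alpha}_{\rm loc}(U,\R^{N})$.
\end{proposition}

\begin{proof}
The assumptions are strict inequalities. Hence there are $r_{0}\in(r/2,r)$ and a ball $U$ centered at $x_{0}$ such that, for all $y\in U$, the ball $B_{r_{0}}(y)$ lies in $B$ and satisfies the same assumptions.

Fix $y\in U$, and set $r_{j}:=\theta_{0}^{j}r_{0}$, $B^{j}:=B_{r_{j}}(y)$ and $\F_{j}:=\F(B^{j})$. Take $\varepsilon_{0}$ and $c_{1}$ from Proposition \ref{onestep}, for the parameters $T+1$ and $c_{*}M$. We claim that, if $\varepsilon_{1}\le\varepsilon_{0}$ is small enough, then for all $j\ge0$
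\begin{equation}\label{ind}
|V(A_{B^{j}})|\le T+1,\qquad\F_{j}\le\varepsilon_{0},\qquad B^{j}\ \mbox{is }c_{*}M\mbox{-tame}.
\end{equation}
This is true for $j=0$. Assume it up to the index $j$. Then
\begin{equation}\label{rec}
\F_{i+1}\le\tfrac12\F_{i}+c_{1}r_{i}\qquad\mbox{for }0\le i\le j.
\end{equation}
Summing and absorbing, we get $\sum_{i\le j+1}\F_{i}\le(2+4c_{1})\varepsilon_{1}$. By \eqref{nest},
$$
|V(A_{B^{j+1}})|\le T+\theta_{0}^{-n/2}(2+4c_{1})\varepsilon_{1}.
$$
By \eqref{theta}, for $s\in[r_{i+1},r_{i}]$ and $i\le j$ we have $\Theta(B_{s}(y))\le\theta_{0}^{1-n}\Theta(B^{i})\le c_{T}\varepsilon_{1}$. If $c_{T}\varepsilon_{1}\le\eta$, then Lemma \ref{tame}, applied between the radii $r_{0}$ and $r_{j+1}$, shows that $B^{j+1}$ is $c_{*}M$-tame. So a small choice of $\varepsilon_{1}$, independent of $j$, gives \eqref{ind} for $j+1$.

Now \eqref{rec} holds for all $i$. It implies $\F_{j}\le C(3/4)^{j}$, and \eqref{holder} follows from \eqref{nest}.

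Covering $U$ by at most $Cs^{-n}$ balls of radius $s$ centered in $U$, we obtain $\Hn(J_{u}\cap U)\le Cs^{2\alpha}$. Thus $\Hn(J_{u}\cap U)=0$. By Campanato's theorem, $V(\A u)$ is locally $\alpha$-H\"older continuous in $U$, and so is $\A u$. On balls compactly contained in $U$, Lemma \ref{whit} applies with $E=\emptyset$ for large $\lambda$. Hence $u\in W^{1,p}_{\rm loc}(U)$.

This finishes the proof in setting (a). In setting (b), we conclude by applying the Schauder estimates to the identity $\Delta u=2\operatorname{div}e(u)-D\operatorname{tr}e(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Consider the following property of a point $x\in\Omega$:
\begin{equation}\label{prop}
\lim_{s\to0}\F(B_{s}(x))=0\qquad\mbox{and}\qquad\limsup_{s\to0}|V(A_{B_{s}(x)})|<\infty.
\end{equation}
It holds when $x\in\Omega_{u}$. It also holds when $\mathbf{P}(x,r)<\infty$. Indeed, by \eqref{nest} we have $\sum_{j\ge1}\F(B_{2^{-j}r}(x))\le c\,\mathbf{P}(x,r)$, and this sum controls the increments of the averages.

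Assume \eqref{prop}. By \eqref{theta}, $\Theta(B_{s}(x))\to0$. By Lemma \ref{tame}, there is $M$ such that all sufficiently small balls $B_{s}(x)$ are $M$-tame. So Proposition \ref{epsreg} applies on a small ball centered at $x$. It shows that $u$ is of class $C^{1,\alpha}$ near $x$, and \eqref{holder} shows that $\mathbf{P}(x,r)<\infty$ for small $r$.
\end{proof}

\section{The size of the singular set}
Let $Z$ be the set of points $x\in\Omega$ satisfying \eqref{zero}. Equivalently, $x\in Z$ if $\Theta(B_{r}(x))\to0$ as $r\to0$. We apply the density theorem \cite[Theorem 2.56]{afp} to the measures $|\A u|^{p}\dx$ and $\Hn\llcorner J_{u}$, and obtain
\begin{equation}\label{dens}
\Hn\left(\Omega\setminus(Z\cup J_{u})\right)=0.
\end{equation}
It remains to show that the potential is finite at most points of $Z$.

\begin{proposition}\label{dim}
If $\gamma$ is an exponent for which Proposition \ref{sum} holds, then $\dim_{\mathcal{H}}(\Sigma_{u}\cap Z)\le n-\gamma$.
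\end{proposition}

\begin{proof}
For integers $M,k\ge1$, let $Z_{M,k}$ be the set of points $x\in\Omega$ with $\dist(x,\partial\Omega)>1/k$ such that, for every $s\le1/k$, the ball $B_{s}(x)$ is $M$-tame and $\Theta(B_{s}(x))\le\Theta_{1}$. Here $\Theta_{1}$ is the threshold associated with $M$ in Proposition \ref{sum}. By Lemma \ref{tame}, these countably many sets cover $Z$. So we may fix $M$ and $k$.

Let $r_{j}:=\theta^{j}/k$, and let $P_{j}$ be a maximal $(r_{j}/64)$-separated subset of $Z_{M,k}$. It is finite, the balls $B_{r_{j}/64}(x)$ with $x\in P_{j}$ cover $Z_{M,k}$, and the balls $B_{r_{j}}(x)$ have bounded overlap. Set
$$
S_{j}:=\sum_{x\in P_{j}}\E(B_{r_{j}}(x)).
$$
For each $x\in P_{j}$, we apply \eqref{sumdec} with $P=P_{j+1}\cap B_{r_{j}/64}(x)$. Summing over $x$, we get
$$
S_{j+1}\le\theta^{\gamma}S_{j}+cc_{2}r_{j}^{2}\int_{\Omega}(1+|\A u|^{p})\dx.
$$
Since $\gamma<2$, it follows that $S_{j}\le Cr_{j}^{\gamma}$, with $C$ independent of $j$.

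Fix $\beta\in(0,\gamma)$, and let $P_{j}^{*}$ be the set of points $x\in P_{j}$ with $\F(B_{r_{j}}(x))^{2}>r_{j}^{\beta}$. Then $\#P_{j}^{*}\le Cr_{j}^{\gamma-\beta-n}$. Hence the set
$$
\mathcal{N}:=\bigcap_{i\ge0}\ \bigcup_{j\ge i}\ \bigcup_{x\in P_{j}^{*}}B_{r_{j}}(x)
$$
is $\mathcal{H}^{d}$-null for every $d>n-\gamma+\beta$.

Let $y\in Z_{M,k}\setminus\mathcal{N}$. For all large $j$, the point $y$ lies within distance $r_{j}/64$ of a point of $P_{j}\setminus P_{j}^{*}$. By \eqref{nest},
$$
\F(B_{s}(y))\le Cr_{j}^{\beta/2}\qquad\mbox{for }r_{j+1}/2\le s\le r_{j}/2.
$$
Therefore $\mathbf{P}(y,r)<\infty$ for small $r$, and $y\in\Omega_{u}$ by Theorem \ref{t4}. This shows that $\dim_{\mathcal{H}}(\Sigma_{u}\cap Z_{M,k})\le n-\gamma+\beta$. We conclude by letting $\beta\to0$.
\end{proof}

\subsection{Proof of Theorems \ref{t1} and \ref{t3}}
Under \eqref{conv}, Proposition \ref{dim} applies with every $\gamma<p_{-}$. Hence
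$$
\dim_{\mathcal{H}}(\Sigma_{u}\cap Z)\le n-p_{-}<n-1.
$$
Together with \eqref{dens}, this gives $\Hn(\Sigma_{u}\setminus J_{u})=0$. Since $\Omega\cap\overline{J_{u}}\subset\Sigma_{u}$, \eqref{closed} follows, and Theorem \ref{t1} is proved.

Under \eqref{sqc}, Proposition \ref{dim} applies with some $\gamma\equiv\gamma(\texttt{data})\in(0,1)$. By \eqref{dens}, we also have $\Hn(\Sigma_{u}\setminus Z)<\infty$. This proves Theorem \ref{t3}.\qed

\subsection{Strong minimizers and proof of Theorem \ref{t2}}
The function $G$ satisfies \eqref{assg} after enlarging $L$. Along a minimizing sequence for $\mathcal{F}$, the quantities $\|w\|_{L^{p}}$, $\|\A w\|_{L^{p}}$ and $\Hn(J_{w})$ are bounded. We apply the compactness theorem \cite[Theorem 4.36]{afp} in setting (a), and \cite[Theorem 11.3]{dm} in setting (b). They give a subsequence that converges almost everywhere to some $u\in\Sp(\Omega)$, with weak convergence of $\A w$ and lower semicontinuity of $\Hn(J_{w})$. Since $F$ is convex and $G\ge0$, the map $u$ minimizes $\mathcal{F}$.

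Set $K:=\Sigma_{u}$. This set is relatively closed, and $u\in C^{1}(\Omega\setminus K,\R^{N})$. By Theorem \ref{t1}, $\Hn(K)=\Hn(J_{u})$. Thus $\mathcal{E}(u,K)=\mathcal{F}(u)$.

Conversely, let $(w,K')$ be an admissible pair with $\mathcal{E}(w,K')<\infty$. For every unit vector $\nu$, almost every line parallel to $\nu$ meets $K'$ in finitely many points, and the integral of their number over these lines is at most $\Hn(K')$. Off these points, the slices of $w$ in setting (a), and of $w\cdot\nu$ in setting (b), are of class $C^{1}$, with derivative bounded by $|\A w|$. The slicing characterizations in \cite{afp,dm} then give $w\in\Sp(\Omega)$, and clearly $J_{w}\subset K'$. Therefore
$$
\mathcal{E}(u,K)=\mathcal{F}(u)\le\mathcal{F}(w)\le\mathcal{E}(w,K').
$$
Finally, the integrand \eqref{grif} satisfies \eqref{growth} and \eqref{conv} for every $p>1$.\qed

\begin{thebibliography}{99}
\bibitem{aff} E. Acerbi, I. Fonseca, N. Fusco, Regularity results for equilibria in a variational model for fracture. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997), 889--902.
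\bibitem{af} E. Acerbi, N. Fusco, A regularity theorem for minimizers of quasiconvex integrals. \emph{Arch. Ration. Mech. Anal.} 99 (1987), 261--281.
\bibitem{am} L. Ambrosio, On the lower semicontinuity of quasiconvex integrals in $SBV(\Omega,\R^{k})$. \emph{Nonlinear Anal.} 23 (1994), 405--425.
\bibitem{afp} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.
\bibitem{ccs} F. Cagnetti, A. Chambolle, L. Scardia, Korn and Poincar\'e--Korn inequalities for functions with a small jump set. \emph{Math. Ann.} 383 (2022), 1179--1216.
\bibitem{cl} M. Carriero, A. Leaci, $S^{k}$-valued maps minimizing the $L^{p}$ norm of the gradient with free discontinuities. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 18 (1991), 321--352.
\bibitem{cci} A. Chambolle, S. Conti, F. Iurlano, Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy. \emph{J. Math. Pures Appl.} 128 (2019), 119--139.
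\bibitem{cfi1} S. Conti, M. Focardi, F. Iurlano, Existence of strong minimizers for the Griffith static fracture model in dimension two. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019), 455--474.
\bibitem{cfi2} S. Conti, M. Focardi, F. Iurlano, A note on the Hausdorff dimension of the singular set of solutions to elasticity type systems. \emph{Commun. Contemp. Math.} 21 (2019); arXiv:1804.09945.
\bibitem{dm} G. Dal Maso, Generalised functions of bounded deformation. \emph{J. Eur. Math. Soc.} 15 (2013), 1943--1997.
\bibitem{dft} G. Dal Maso, G. A. Francfort, R. Toader, Quasistatic crack growth in nonlinear elasticity. \emph{Arch. Ration. Mech. Anal.} 176 (2005), 165--225.
\bibitem{df} C. De Filippis, Quasiconvexity and partial regularity via nonlinear potentials. \emph{J. Math. Pures Appl.} 163 (2022), 11--82.
\bibitem{dkms} C. De Filippis, J. Kristensen, G. Mingione, A. Strong, The singular set of minima of multiple integrals. arXiv:2609.11546 (2026).
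\bibitem{ds} C. De Filippis, B. Stroffolini, Singular multiple integrals and nonlinear potentials. \emph{J. Funct. Anal.} 285 (2023), 109952.
\bibitem{dcl} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set. \emph{Arch. Ration. Mech. Anal.} 108 (1989), 195--218.
\bibitem{de} L. Diening, F. Ettwein, Fractional estimates for non-differentiable elliptic systems with general growth. \emph{Forum Math.} 20 (2008), 523--556.
\bibitem{drs} L. Diening, M. R\r{u}\v{z}i\v{c}ka, K. Schumacher, A decomposition technique for John domains. \emph{Ann. Acad. Sci. Fenn. Math.} 35 (2010), 87--114.
\bibitem{ev} L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations. \emph{Arch. Ration. Mech. Anal.} 95 (1986), 227--252.
\bibitem{eg} L. C. Evans, R. F. Gariepy, Blowup, compactness and partial regularity in the calculus of variations. \emph{Indiana Univ. Math. J.} 36 (1987), 361--371.
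\bibitem{ff} I. Fonseca, N. Fusco, Regularity results for anisotropic image segmentation models. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 24 (1997), 463--499.
\bibitem{fm} G. A. Francfort, J.-J. Marigo, Revisiting brittle fracture as an energy minimization problem. \emph{J. Mech. Phys. Solids} 46 (1998), 1319--1342.
\bibitem{fmt} N. Fusco, G. Mingione, C. Trombetti, Regularity of minimizers for a class of anisotropic free discontinuity problems. \emph{J. Convex Anal.} 8 (2001), 349--367.
\bibitem{giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}. World Scientific, 2003.
\bibitem{gt} A. Guerra, R. Tione, A singular minimizer of a smooth strongly polyconvex functional in two dimensions. arXiv:2609.32404 (2026).
\bibitem{km} J. Kristensen, G. Mingione, The singular set of Lipschitzian minima of multiple integrals. \emph{Arch. Ration. Mech. Anal.} 184 (2007), 341--369.
\bibitem{kumi} T. Kuusi, G. Mingione, Partial regularity and potentials. \emph{J. \'Ec. polytech. Math.} 3 (2016), 309--363.
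\bibitem{mi} G. Mingione, The singular set of solutions to non-differentiable elliptic systems. \emph{Arch. Ration. Mech. Anal.} 166 (2003), 287--301.
\bibitem{sy} V. \v{S}ver\'ak, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals. \emph{Proc. Natl. Acad. Sci. USA} 99 (2002), 15269--15276.
\end{thebibliography}

\end{document}
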